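\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Unconditional uniqueness for the cubic wave equation\\ at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that solutions of the cubic wave equation on $\R^3$ or $\T^3$ are unique in $C_t(H^{1/2}\times H^{-1/2})$, for either sign of the nonlinearity and without any auxiliary space-time norm. This regularity is scaling critical, and it is the lowest Sobolev regularity at which the nonlinearity is defined. For the focusing equation on $\R^3$, uniqueness fails once $H^{1/2}$ is enlarged to a Besov space $B^{1/2}_{2,p}$ with $p>2$.\\
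The main obstacle is the failure of the endpoint Strichartz estimate in three dimensions. In loose analogy with Bringmann's approach to almost sure scattering, we replace the missing estimate by a wave packet decomposition and an analysis of bushes. The resulting bound has no logarithmic loss, and we apply it to each frequency on its own greedily selected time intervals.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the cubic wave equation in three space dimensions,
\begin{equation}\label{eq:nlw}
\begin{cases}
\partial_t^2u-\Delta u+\kappa u^3=0, & (t,x)\in\R\times\R^3,\\
u|_{t=0}=u_0,\quad \partial_tu|_{t=0}=u_1 .
\end{cases}
\end{equation}
Here $u$ is real-valued. The equation is defocusing for $\kappa=1$ and focusing for $\kappa=-1$. We write
\[
u[t]:=(u(t),\partial_tu(t)),\qquad \cH^s:=H^s\times H^{s-1},\qquad \dot\cH^s:=\dot H^s\times\dot H^{s-1}.
\]
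The rescaling $u\mapsto\lambda u(\lambda t,\lambda x)$ maps solutions to solutions and preserves the $\dot\cH^{1/2}$-norm. The regularity $s=1/2$ is also critical in a second sense: $H^s(\R^3)$ embeds into $L^3_{\mathrm{loc}}$ exactly when $s\ge1/2$. At $s=1/2$, the Sobolev embedding places $u^3$ in $L^1_x$ and in no better Lebesgue space.

The Cauchy problem at this regularity can be solved by a contraction argument.

\begin{thm}[Local well-posedness \cite{LS95}]\label{thm:lwp}
Let $(u_0,u_1)\in\dot\cH^{1/2}(\R^3)$. On some interval $I$ around $0$, there is a solution of \eqref{eq:nlw} such that
\begin{equation}\label{eq:class}
u[\cdot]\in C(I;\dot\cH^{1/2})\qquad\text{and}\qquad u\in L^4(I\times\R^3).
\end{equation}
It is the only solution with both properties. If the data are small, one can take $I=\R$.
\end{thm}

Local well-posedness also holds in $\cH^{1/2}(\T^3)$, see \cite{Tzvetkov}. Below the critical regularity the problem is ill-posed \cite{CCT03,LS95}. For radial data and $\kappa=1$, Dodson \cite{Dodson21} proved that the solution in Theorem \ref{thm:lwp} is global and scatters.

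\subsection{The unconditional uniqueness problem}

The $L^4$-condition in \eqref{eq:class} comes from the method of proof. It is not needed to make sense of the equation, and solutions constructed in a different way have no obvious reason to satisfy it. Following Kato \cite{Kato95}, one says that uniqueness is \emph{unconditional} if it holds among all solutions that are continuous in time with values in the space of the data.

For wave equations with an energy-subcritical power, unconditional uniqueness in the energy space goes back to Ginibre and Velo \cite{GV85}. Furioli, Planchon, and Terraneo \cite{FPT03} studied the question in other Sobolev spaces. For the energy-critical power, it was proved by Planchon \cite{Planchon03} in dimensions four and five, and by Bulut, Czubak, Li, Pavlovi\'c, and Zhang \cite{BCLPZ} in higher dimensions. In dimension three, Masmoudi and Planchon \cite{MP06} obtained uniqueness for the defocusing energy-critical equation under a local energy inequality. As pointed out in \cite{BCLPZ}, the difficulty in three dimensions is that the endpoint Strichartz estimate
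\begin{equation}\label{eq:false}
\|e^{it|\nabla|}P_Nf\|_{L^2_tL^\infty_x(\R\times\R^3)}\lesssim N\|f\|_{L^2}
\end{equation}
is false, even with the dyadic frequency projection $P_N$ \cite{KM93,MS98,Tao06}.

For the cubic equation \eqref{eq:nlw}, unconditional uniqueness in $\cH^s$ is immediate when $s\ge3/4$, since then $H^s\subset L^4$. We know of no earlier result that reaches $s=1/2$. There, the nonlinearity has to be measured in $L^1_x$, and the corresponding Strichartz estimate is the dual of \eqref{eq:false}. The closest result is the recent theorem of Luo and Zheng \cite{LZ26} on unconditional uniqueness for the cubic Schr\"odinger equation in $\dot H^{1/2}(\R^3)$. That equation has the same scaling and the same borderline nonlinearity, but it disperses faster, and its endpoint Strichartz estimate is true.

\subsection{Main results and ideas}

Our argument allows for a rough term $F$ in the nonlinearity, as it appears in random data problems. Let $\Box:=\partial_t^2-\Delta$, and consider
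\begin{equation}\label{eq:forced}
\Box v+\kappa(v+F)^3=0 .
\end{equation}
The equation \eqref{eq:nlw} is the case $F=0$.

\begin{definition}[Solutions]
Let $X=\R^3$ or $X=\T^3:=\R^3/\Z^3$, let $I$ be a compact interval, and let $F\in L^4(I\times X)$. An \emph{$\cH^{1/2}$-solution} on $I$ is a function $v$ with $v[\cdot]\in C(I;\cH^{1/2}(X))$ which satisfies \eqref{eq:forced} in the sense of distributions. On $\R^3$, we define $\dot\cH^{1/2}$-solutions in the same way.
\end{definition}

\begin{thm}[Unconditional uniqueness]\label{thm:main}
Let $\kappa=\pm1$, let $X=\R^3$ or $\T^3$, let $I$ be a compact interval, and let $F\in L^4(I\times X)$.
\begin{enumerate}
\item Every $\cH^{1/2}$-solution of \eqref{eq:forced} on $I$ belongs to $L^4(I\times X)$.
\item If $v$ and $\widetilde v$ are $\cH^{1/2}$-solutions on $I$ and $v[t_0]=\widetilde v[t_0]$ for some $t_0\in I$, then $v=\widetilde v$.
\end{enumerate}
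On $\R^3$, both statements also hold for $\dot\cH^{1/2}$-solutions.
\end{thm}

Thus the $L^4$-condition can be removed from the uniqueness statement of Theorem \ref{thm:lwp}, and \eqref{eq:nlw} has unconditional uniqueness in $\cH^s$ for every $s\ge1/2$. One may also take $F$ to be a random linear wave. For instance, the solutions $u=F+v$ of Burq and Tzvetkov \cite{BT14}, for which $v[\cdot]\in C_t\cH^1(\T^3)$, remain unique if one only asks that $v[\cdot]\in C_t\cH^{1/2}(\T^3)$.

The next result shows that Theorem \ref{thm:main} is sharp even on the Besov scale. Recall that $H^{s}=B^{s}_{2,2}$.

\begin{thm}[Non-uniqueness in larger spaces]\label{thm:sharp}
Let $\kappa=-1$. There are $T>0$ and two different distributional solutions of \eqref{eq:nlw} on $[0,T]\times\R^3$ with the same compactly supported data, both of which satisfy
\[
u\in C([0,T];L^3)\qquad\text{and}\qquad u[\cdot]\in C\big([0,T];B^{1/2}_{2,p}\times B^{-1/2}_{2,p}\big)\quad\text{for all }p>2 .
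\]
In particular, both are continuous in $\cH^s$ for every $s<1/2$.
\end{thm}

Our strategy loosely resembles Bringmann's proof of almost sure scattering for the energy-critical wave equation in four dimensions \cite{Bringmann}. In that problem, the missing estimate is an $L^1_tL^\infty_x$-bound for a random linear wave. Bringmann works around it by splitting the wave into unit-scale packets and studying their \emph{bushes}, the families of packets through a common point, in the spirit of Bourgain \cite{Bourgain91}. This gives an estimate for one frequency on time intervals adapted to that frequency. The scales are then summed and the errors absorbed.

We borrow the language of packets and bushes in working around \eqref{eq:false}. There is no randomness in our problem and, since the energy is infinite, no flux estimate. The packets are the waves emitted by the nonlinearity from small space-time cubes, and each of them lives near a light cone. Two such cones have a small intersection if their vertices are far apart in time. If one simply adds up all pairwise intersections, one finds the logarithm responsible for the failure of \eqref{eq:false}. However, only a limited mass is emitted at each time, so the first and last packets of a heavy bush are far apart. This removes the logarithm from every $L^r_x$-norm with $2<r<\infty$. In particular, we show that
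\begin{equation}\label{eq:intro_retarded}
\Big\|\int_{-\infty}^t\frac{\sin((t-s)|\nabla|)}{|\nabla|}P_Ng(s)\dd s\Big\|_{L^4_{t,x}}\lesssim N^{1/2}\|g\|_{L^2_tL^1_x}.
\end{equation}
This is exactly what \eqref{eq:false} would have given. Other inhomogeneous estimates beyond the admissible range can be found in \cite{BCL,Foschi05,GLNY}, but we have not found \eqref{eq:intro_retarded} in the literature.

The following heuristic explains how \eqref{eq:intro_retarded} is used. Let $a_N$ be the $\cH^{1/2}$-norm of $P_Nu[t]$, and let $H$ be the $L^1_x$-norm of the cube of the high-frequency part of $u$. Pretend that both are constant in time, and ignore the low frequencies. On an interval of length $\ell$, we get
\[
\|P_Nu\|_{L^4_{t,x}}\lesssim a_N+(N\ell)^{1/2}H .
\]
The linear theory gives no comparable bound for $a_N$ at the end of the interval, because \eqref{eq:false} is false. But we do not need one, since the hypothesis of Theorem \ref{thm:main} controls $a_N$ at all times. We may therefore restart the estimate as often as we like, and we choose $\ell=a_N^2/(NH^2)$. The time average of $\|P_Nu\|_{L^4_x}^4$ is then $O(Na_N^2H^2)$, so that on average
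\begin{equation}\label{eq:heuristic}
H\lesssim\sum_{N\gg1}\|P_Nu\|_{L^2_x}\|P_Nu\|_{L^4_x}^2\lesssim\Big(\sum_{N\gg1}a_N^2\Big)H .
\end{equation}
The sum is small, so the high frequencies cannot sustain themselves. A logarithmic loss in \eqref{eq:intro_retarded} would put an unbounded factor into \eqref{eq:heuristic}. Square summability is equally important: the singular solution behind Theorem \ref{thm:sharp} satisfies $a_N\lesssim(\log N)^{-1/2}$.

Section \ref{sec:packets} proves \eqref{eq:intro_retarded}, and Section \ref{sec:greedy} selects the time intervals. Theorem \ref{thm:sharp} is proved in Section \ref{sec:nonlinear}, and Theorem \ref{thm:main} in Section \ref{sec:final}.

\section{Notation and preliminaries}

We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on fixed Lebesgue exponents and cut-off functions. The letters $L,M,N,R$ denote dyadic numbers in $\{1,2,4,\dots\}$. We abbreviate $\|\cdot\|_r:=\|\cdot\|_{L^r(\R^3)}$.

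\subsection{Harmonic analysis}

Fix a radial $\varphi\in C_c^\infty(\R^3)$ which equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$, and let $\psi(\xi):=\varphi(\xi)-\varphi(2\xi)$. The projection $P_1$ has the symbol $\varphi(\xi)$, and for $N\ge2$ the projection $P_N$ has the symbol $\psi(\xi/N)$. We set
\[
f_N:=P_Nf,\qquad f_{\le N}:=\sum_{M\le N}f_M,\qquad f_{>N}:=f-f_{\le N}.
\]
The $B^s_{2,p}$-norm of $f$ is the $\ell^p$-norm of the sequence $N^s\|f_N\|_2$. We measure $f_N$ by the three quantities
\begin{equation}\label{eq:abc}
\alpha_N:=N^{1/2}\|f_N\|_2,\qquad \beta_N:=N^{-1/3}\|f_N\|_5^{10/3},\qquad \gamma_N:=\|f_N\|_4^4 .
\end{equation}
The inequalities of Bernstein and H\"older give
\begin{equation}\label{eq:bernstein}
\beta_N\lesssim N\alpha_N^{10/3},\qquad \gamma_N\lesssim N\alpha_N^4,\qquad \gamma_N\le\alpha_N^{2/3}\beta_N .
\end{equation}

\begin{lem}[Low and high frequencies]\label{lem:fixed}
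For all $f\in L^2(\R^3)$ and all $N$,
\begin{align}
\|f_{\le N}\|_4^4&\lesssim\Big(\sup_M\alpha_M\Big)^{2/3}\sum_{M\le N}\beta_M,\label{eq:low}\\
\|f_{>N}\|_3^6&\lesssim\Big(\sum_M\alpha_M^2\Big)\sum_{M>N}\frac{\gamma_M}{M},\label{eq:high}\\
\|f\|_3^3&\lesssim\sum_M\alpha_M^3.\label{eq:besov}
\end{align}
\end{lem}

\begin{proof}
Let $A:=\sup_M\alpha_M$. By \eqref{eq:abc}, \eqref{eq:bernstein}, and the inequality $\|f_M\|_{10/3}\le\|f_M\|_2^{1/3}\|f_M\|_5^{2/3}$,
\[
\|f_M\|_5=M^{\frac1{10}}\beta_M^{\frac3{10}},\qquad \|f_M\|_4\le A^{\frac16}\beta_M^{\frac14},\qquad \|f_M\|_{10/3}\le M^{-\frac1{10}}A^{\frac13}\beta_M^{\frac15}.
\]
We expand the fourth power and order the frequencies. Since $\frac3{10}+\frac14+\frac14+\frac15=1$,
\begin{align*}
\|f_{\le N}\|_4^4&\lesssim\sum_{M_1\le M_2\le M_3\le M_4\le N}\|f_{M_1}\|_5\|f_{M_2}\|_4\|f_{M_3}\|_4\|f_{M_4}\|_{10/3}\\
&\le A^{2/3}\sum_{M_1\le M_2\le M_3\le M_4\le N}\Big(\frac{M_1}{M_4}\Big)^{1/10}(\beta_{M_1}+\beta_{M_2}+\beta_{M_3}+\beta_{M_4}).
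\end{align*}
If one of the four frequencies is fixed, the sum of $(M_1/M_4)^{1/10}$ over the other three is bounded. This proves \eqref{eq:low}.

Next, let $b_M:=M^{-1/4}\|f_M\|_4$. In the same way,
\[
\|f_{>N}\|_3^3\lesssim\sum_{N<M_1\le M_2\le M_3}\|f_{M_1}\|_4\|f_{M_2}\|_4\|f_{M_3}\|_2
\le\sum_{M_3>N}\alpha_{M_3}\bigg(\sum_{N<M\le M_3}\Big(\frac M{M_3}\Big)^{1/4}b_M\bigg)^2 .
\]
By the inequalities of Cauchy--Schwarz and Young, this is $\lesssim\|\alpha\|_{\ell^2}\|(b_M)_{M>N}\|_{\ell^4}^2$, which gives \eqref{eq:high}. The same computation with all frequencies included gives $\|f\|_3^3\lesssim\|\alpha\|_{\ell^3}\|b\|_{\ell^3}^2$. Since $b_M\lesssim\alpha_M$, we obtain \eqref{eq:besov}.
\end{proof}

We also use the Hardy--Littlewood maximal inequality on $\Z$ and the discrete Hardy--Littlewood--Sobolev inequality
\begin{equation}\label{eq:hls}
\sum_{i,j\in\Z}\frac{|H_i||H_j|}{(1+|i-j|)^{2/r}}\lesssim\|H\|_{\ell^{r'}}^2,\qquad 2<r<\infty,\quad \frac1r+\frac1{r'}=1 .
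\end{equation}

\subsection{Strichartz estimates}

For $g$ supported in a bounded time interval, define the Duhamel integral
\[
\cD g(t):=\int_{-\infty}^t\frac{\sin((t-s)|\nabla|)}{|\nabla|}g(s)\dd s .
\]
If $v[\cdot]$ is continuous in $\cH^{1/2}$ or $\dot\cH^{1/2}$ and $\Box v\in L^1_tH^{-2}_x$, then $v$ is given by Duhamel's formula from any initial time, by uniqueness for the linear equation. This covers all solutions below, because $L^1$ and $L^{4/3}$ embed into $H^{-2}$.

In this paper, a pair $(q,r)$ is called \emph{admissible} if
\[
2<r<\infty\qquad\text{and}\qquad\frac1q+\frac1r=\frac12 .
\]
Note that $2<q<\infty$. The pairs needed for the nonlinear problem are $(4,4)$ and $(10/3,5)$.

\begin{lem}[Strichartz estimates \cite{GV95,KT98,LS95}]\label{lem:strichartz}
Let $J$ be a compact interval and $t_0\in J$. If $\Box v=g$ on $J\times\R^3$, then for all admissible $(q,r)$ and all $N\ge2$,
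\begin{equation}\label{eq:str_N}
\|v_N\|_{L^q_tL^r_x(J\times\R^3)}\lesssim N^{\frac12-\frac2r}\Big(\|v_N[t_0]\|_{\cH^{1/2}}+\|g\|_{L^{4/3}(J\times\R^3)}\Big).
\end{equation}
If $\Box v=g+G$ and $|J|\le1$, then
\begin{equation}\label{eq:str}
\|v\|_{L^4(J\times\R^3)}+\|v[\cdot]\|_{C(J;\cH^{1/2})}\lesssim\|v[t_0]\|_{\cH^{1/2}}+\|g\|_{L^{4/3}(J\times\R^3)}+\|G\|_{L^1(J;H^{-1/2})}.
\end{equation}
Free waves with data in $\dot\cH^{1/2}$ belong to $L^4(\R\times\R^3)$.
\end{lem}

The cited estimates are stated in homogeneous spaces. The low frequencies in \eqref{eq:str} are covered by Bernstein's inequality, since $|J|\le1$. By finite speed of propagation, \eqref{eq:str} also holds on $\T^3$.

\section{Wave packet decomposition and bushes}\label{sec:packets}

The goal of this section is the following substitute for \eqref{eq:false}.

\begin{prop}[Retarded endpoint estimate]\label{prop:retarded}
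Let $(q,r)$ be admissible and $N\ge2$. For all $g\in L^2_tL^1_x(\R\times\R^3)$ supported in a bounded time interval,
\begin{equation}\label{eq:retarded}
\|P_N\cD g\|_{L^q_tL^r_x(\R\times\R^3)}\lesssim N^{1-\frac2r}\|g\|_{L^2_tL^1_x(\R\times\R^3)}.
\end{equation}
\end{prop}

Since $\frac32-\frac1q-\frac3r=1-\frac2r$, scaling reduces \eqref{eq:retarded} to
\begin{equation}\label{eq:unit}
\|P\cD g\|_{L^q_tL^r_x}\lesssim\|g\|_{L^2_tL^1_x},
\end{equation}
where $P$ has the symbol $\psi(\xi)$. We cut $g$ into unit cubes in space-time. The wave emitted from one cube is concentrated near a light cone. For $(j,l)\in\Z\times\Z^3$, we therefore define
\[
\Gamma_{j,l}:=\big\{(t,x)\colon t\ge j,\ \big||x-l|-(t-j)\big|\le4\big\}.
\]

\begin{lem}[Decomposition into conic wave packets]\label{lem:packets}
There are coefficients $c_{j,l}\ge0$ such that
\begin{equation}\label{eq:packets}
|P\cD g(t,x)|\lesssim\sum_{j\le t}\ \sum_{l\in\Z^3}\frac{c_{j,l}}{1+t-j}\,1_{\Gamma_{j,l}}(t,x),
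\end{equation}
and such that the masses $H_j:=\sum_lc_{j,l}$ satisfy $\|H\|_{\ell^2}\lesssim\|g\|_{L^2_tL^1_x}$.
\end{lem}

\begin{proof}
For $t>0$, Kirchhoff's formula shows that $P\sin(t|\nabla|)/|\nabla|$ has the convolution kernel $K(t)=(4\pi t)^{-1}\,k*\sigma_t$. Here $k$ is the kernel of $P$, and $\sigma_t$ is the surface measure on the sphere $\{|x|=t\}$. Since $k$ is a Schwartz function, $|k|\lesssim\sum_{n\in\Z^3}\langle n\rangle^{-4}1_{B(n,1)}$. Moreover, $\sigma_t(B(x,1))\lesssim\min(1,t^2)$, and this measure vanishes unless $||x|-t|\le1$. Hence
\[
|K(t,x)|\lesssim\frac1{1+t}\sum_{n\in\Z^3}\langle n\rangle^{-4}\,1_{\{||x-n|-t|\le1\}} .
\]
Let $Q_{j,l}:=(j,l)+[0,1)^4$, and let $(s,y)\in Q_{j,l}$ with $s\le t$. Then $1+t-s\ge\frac12(1+t-j)$. Also, $||x-y-n|-(t-s)|\le1$ implies $(t,x)\in\Gamma_{j,l+n}$, because $2+\sqrt3\le4$. Thus \eqref{eq:packets} holds with
\[
c_{j,l}:=\sum_{n\in\Z^3}\langle n\rangle^{-4}\int_{Q_{j,l-n}}|g|\dd y\dd s .
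\]
Finally, $H_j\lesssim\int_j^{j+1}\|g(s)\|_1\dd s$, and the bound on $\|H\|_{\ell^2}$ follows from Cauchy--Schwarz.
\end{proof}

At a fixed time, each packet occupies a spherical shell. The next lemma is the only geometric fact that we need. Bounds of this kind underlie C\'ordoba's $L^2$-argument \cite{Cordoba77} and its version for spheres by Kolasa and Wolff \cite{KW99}.

\begin{lem}[Intersection of two shells]\label{lem:shells}
Let $y_1,y_2\in\R^3$ and $0\le\rho_1,\rho_2\le2L$. The shells $S_i:=\{x\colon||x-y_i|-\rho_i|\le4\}$ satisfy
\[
|S_1\cap S_2|\lesssim\frac{L^2}{1+|\rho_1-\rho_2|}.
\]
\end{lem}

\begin{proof}
Since $|S_1|\lesssim L^2$, we may assume that $|\rho_1-\rho_2|\ge16$ and that the shells intersect. The triangle inequality then gives
\[
d:=|y_1-y_2|\ge|\rho_1-\rho_2|-8\ge\tfrac12|\rho_1-\rho_2| .
\]
We use as coordinates the distances $r_i=|x-y_i|$ and the angle $\theta$ around the line through $y_1$ and $y_2$. By the law of cosines, the volume element is $d^{-1}r_1r_2\dd r_1\dd r_2\dd\theta$. On $S_1\cap S_2$, each $r_i$ lies in an interval of length $8$ and is at most $2L+4$. Hence $|S_1\cap S_2|\lesssim L^2/d$.
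\end{proof}

We now sort the packets by their age. For $t\in\R$, let
\[
J_L(t):=\{j\in\Z\colon L\le1+t-j<2L\}.
\]
The \emph{bush} of $(t,x)$ at scale $L$ consists of all packets $\Gamma_{j,l}$ with $j\in J_L(t)$ that contain $(t,x)$. Its weight is
\[
\mu_L(t,x):=\sum_{j\in J_L(t)}\ \sum_{l\in\Z^3}c_{j,l}\,1_{\Gamma_{j,l}}(t,x).
\]
We estimate each bush through its earliest and latest members. This is a simple form of Wolff's two-ends idea \cite{Wolff95}.

\begin{lem}[Bush estimate]\label{lem:bush}
For all $2<r<\infty$, all $L$, and all $t\in\R$,
\[
\|\mu_L(t)\|_r\lesssim L^{2/r}\|H\|_{\ell^{r'}(J_L(t))}.
\]
\end{lem}

\begin{proof}
Throughout the proof, the indices $i,j,k$ and the norms of $H$ are restricted to $J_L(t)$. Let $m_j(x):=\sum_lc_{j,l}1_{\Gamma_{j,l}}(t,x)$, so that $\mu:=\mu_L(t,x)=\sum_jm_j(x)$. By the definition of $H_j$ and Lemma \ref{lem:shells},
\begin{equation}\label{eq:pair}
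m_j(x)\le H_j\qquad\text{and}\qquad\int_{\R^3}m_im_j\dd x\lesssim\frac{L^2H_iH_j}{1+|i-j|}.
\end{equation}

\emph{Step 1: The two ends of a bush.} Fix $x$, and write
\[
\mu^r=r(r-1)\iint_{0\le\lambda\le\lambda'\le\mu}(\lambda'-\lambda)^{r-2}\dd\lambda\dd\lambda' .
\]
Divide $[0,\mu]$ into consecutive intervals of lengths $m_j(x)$, ordered by $j$. If $\lambda$ lies in the interval with index $i$ and $\lambda'$ in the interval with index $j\ge i$, then
\[
\lambda'-\lambda\le\sum_{k=i}^jm_k(x)\le\sum_{k=i}^jH_k\le(1+j-i)^{1/r}\|H\|_{\ell^{r'}} .
\]
Therefore,
\[
\mu^r\lesssim\|H\|_{\ell^{r'}}^{r-2}\sum_{i\le j}(1+j-i)^{1-\frac2r}\,m_i(x)m_j(x).
\]

\emph{Step 2: Integration.} We integrate in $x$ and apply \eqref{eq:pair} and \eqref{eq:hls}. This gives
\[
\|\mu_L(t)\|_r^r\lesssim L^2\|H\|_{\ell^{r'}}^{r-2}\sum_{i\le j}\frac{H_iH_j}{(1+j-i)^{2/r}}\lesssim L^2\|H\|_{\ell^{r'}}^r .\qedhere
\]
\end{proof}

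It remains to sum over the ages, for which we use Hedberg's argument \cite{Hedberg72}.

\begin{proof}[Proof of Proposition \ref{prop:retarded}]
We prove \eqref{eq:unit}, and may assume that $H\ne0$. For $n\in\Z$, let
\[
\cM(n):=\sup_L\Big(\frac1L\sum_{|j-n|\le2L}H_j^{r'}\Big)^{1/r'} .
\]
Since $r'<2$, the maximal inequality gives $\|\cM\|_{\ell^2}\lesssim\|H\|_{\ell^2}$. Let $t\in[n,n+1)$. By the definition of $\cM$ and H\"older's inequality,
\[
\|H\|_{\ell^{r'}(J_L(t))}\lesssim L^{1/r'}\min\big(\cM(n),L^{-1/2}\|H\|_{\ell^2}\big).
\]
Lemmas \ref{lem:packets} and \ref{lem:bush} now yield
\[
\|P\cD g(t)\|_r\lesssim\sum_LL^{-1}\|\mu_L(t)\|_r\lesssim\sum_LL^{1/r}\min\big(\cM(n),L^{-1/2}\|H\|_{\ell^2}\big)\lesssim\cM(n)^{1-\frac2r}\|H\|_{\ell^2}^{\frac2r}.
\]
In the last step, we split the sum at $L=(\|H\|_{\ell^2}/\cM(n))^2$ and used $0<\frac1r<\frac12$. Since $q(1-\frac2r)=2$, it follows that
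\[
\|P\cD g\|_{L^q_tL^r_x}^q\lesssim\|\cM\|_{\ell^2}^2\|H\|_{\ell^2}^{q-2}\lesssim\|H\|_{\ell^2}^q\lesssim\|g\|_{L^2_tL^1_x}^q .\qedhere
\]
\end{proof}

\section{Greedy selection of time intervals}\label{sec:greedy}

We next make the choice of the length $\ell$ from the introduction rigorous. Applying Strichartz estimates on short intervals, which depend on the frequency or on the forcing term, is a familiar device \cite{BC99,KTz03}. In our setting the intervals must also follow the function
\begin{equation}\label{eq:aN}
a_N(t):=\|v_N[t]\|_{\cH^{1/2}} .
\end{equation}
Indeed, we will have control of $\sup_t\sum_Na_N(t)^2$, but not of $\sum_N\sup_ta_N(t)^2$. It is therefore essential that $a_N(t)$ stays inside the time integral in the next estimate.

\begin{prop}[Single-scale estimate]\label{prop:single}
Let $I=[T_0,T_1]$ and $v[\cdot]\in C(I;\cH^{1/2}(\R^3))$. Suppose that $\Box v=g_1+g_2$, where $g_1\in L^{4/3}(I\times\R^3)$ and $g_2\in L^2_tL^1_x(I\times\R^3)$. Then, for all admissible $(q,r)$ and all $N\ge2$,
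\begin{equation}\label{eq:single}
\int_I\Big(N^{\frac2r-\frac12}\|v_N(t)\|_r\Big)^q\dd t\lesssim a_N(T_0)^q+\int_I\Big(a_N(t)^{q-\frac43}\|g_1(t)\|_{4/3}^{4/3}+a_N(t)^{q-2}N\|g_2(t)\|_1^2\Big)\dd t .
\end{equation}
\end{prop}

\begin{proof}
Fix $\varepsilon>0$ and set $a:=a_N+\varepsilon$. We write
\[
h_1(t):=\|g_1(t)\|_{4/3},\quad p_1:=\tfrac43,\qquad h_2(t):=N^{1/2}\|g_2(t)\|_1,\quad p_2:=2,
\]
and $\Phi(s,t):=\max_{i=1,2}\|h_i\|_{L^{p_i}([s,t])}$. By Duhamel's formula, \eqref{eq:str_N}, and Proposition \ref{prop:retarded}, we have for all $[s,t]\subset I$ that
\begin{equation}\label{eq:one_interval}
N^{\frac2r-\frac12}\|v_N\|_{L^q([s,t];L^r)}\lesssim a(s)+\Phi(s,t).
\end{equation}

\emph{Step 1: The selection.} Let $t_0:=T_0$. Given $t_j<T_1$, let $t_{j+1}$ be the first time $t\in(t_j,T_1]$ at which
\begin{equation}\label{eq:stop}
a(t)\le\max\big(\tfrac12a(t_j),\Phi(t_j,t)\big).
\end{equation}
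If there is no such time, let $t_{j+1}:=T_1$. The functions $a$ and $\Phi$ are uniformly continuous, $a\ge\varepsilon$, and $\Phi(s,s)=0$. Hence there is a $\delta>0$, independent of $j$, such that \eqref{eq:stop} fails whenever $t-t_j\le\delta$. So the times are well-defined, and $t_n=T_1$ for some finite $n$. We set $\Phi_j:=\Phi(t_j,t_{j+1})$.

\emph{Step 2: The forcing terms.} For $t\in[t_j,t_{j+1})$, the condition \eqref{eq:stop} fails, and thus $\|h_i\|_{L^{p_i}([t_j,t])}\le a(t)$. Since $q>p_i$, the fundamental theorem of calculus gives
\[
\|h_i\|_{L^{p_i}([t_j,t_{j+1}])}^q=\frac q{p_i}\int_{t_j}^{t_{j+1}}\|h_i\|_{L^{p_i}([t_j,t])}^{q-p_i}\,h_i(t)^{p_i}\dd t\le\frac q{p_i}\int_{t_j}^{t_{j+1}}a^{q-p_i}h_i^{p_i}\dd t .
\]
Summing in $i$ and $j$, we obtain
\begin{equation}\label{eq:sum_Phi}
\sum_{j<n}\Phi_j^q\lesssim\sum_{i=1}^2\int_Ia^{q-p_i}h_i^{p_i}\dd t .
\end{equation}

\emph{Step 3: The cost of restarting.} If $j+1<n$, then \eqref{eq:stop} holds at $t=t_{j+1}$, so that $a(t_{j+1})^q\le2^{-q}a(t_j)^q+\Phi_j^q$. We sum this inequality and absorb the first term on the right. The result is
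\begin{equation}\label{eq:sum_a}
\sum_{j<n}a(t_j)^q\lesssim a(T_0)^q+\sum_{j<n}\Phi_j^q .
\end{equation}
Now apply \eqref{eq:one_interval} on each $[t_j,t_{j+1}]$, and sum the $q$-th powers using \eqref{eq:sum_Phi} and \eqref{eq:sum_a}. The constants do not depend on $\varepsilon$, and \eqref{eq:single} follows as $\varepsilon\to0$.
\end{proof}

\section{Nonlinear evolution: Local theory and a singular solution}\label{sec:nonlinear}

In this section, we recall the standard theory of \eqref{eq:forced} in $L^4_{t,x}$, which reduces Theorem \ref{thm:main} to its first part. We then construct a solution outside of $L^4_{t,x}$ and prove Theorem \ref{thm:sharp}.

\subsection{Local theory}

\begin{lem}[Existence and uniqueness in $L^4_{t,x}$]\label{lem:L4}\leavevmode
\begin{enumerate}
\item Let $F\in L^4([0,1]\times\R^3)$. For some $T>0$, there is an $\cH^{1/2}$-solution $v\in L^4([0,T]\times\R^3)$ of \eqref{eq:forced} with $v[0]=0$.
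\item In the setting of Theorem \ref{thm:main}, two solutions $v,\widetilde v\in L^4(I\times X)$ with $v[t_0]=\widetilde v[t_0]$ are equal.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $T$ so that the $L^4([0,T]\times\R^3)$-norm of $F$ is small. By \eqref{eq:str}, the map $v\mapsto-\kappa\cD(1_{[0,T]}(v+F)^3)$ is a contraction on a small ball in $L^4([0,T]\times\R^3)$, and its fixed point is continuous in $\cH^{1/2}$. This proves the first part.

For the second part, the difference $w=v-\widetilde v$ satisfies $|\Box w|\le V|w|$, where
\[
V:=2(v+F)^2+2(\widetilde v+F)^2\in L^2(I\times X).
\]
Let $J\subset I$ be an interval with $|J|\le1$ such that $w[\cdot]$ vanishes at one of its endpoints. Then \eqref{eq:str} gives $\|w\|_{L^4(J\times X)}\lesssim\|V\|_{L^2(J\times X)}\|w\|_{L^4(J\times X)}$. Hence $w=0$ on $J$ if $\|V\|_{L^2(J\times X)}$ is small. Starting from $t_0$, finitely many such intervals cover $I$.
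\end{proof}

\subsection{A singular solution}

The equation $-\Delta Q=Q^3$ in three dimensions has distributional solutions with an isolated singularity, whose asymptotics were determined by Aviles \cite{Aviles83}. The idea of deriving non-uniqueness from such solutions comes from the work of Ni and Sacks \cite{NS85} and Terraneo \cite{Terraneo02} on the heat equation. We include a short construction.

\begin{lem}[Singular stationary solution]\label{lem:Q}
Let $B$ be the open unit ball. There is a function $Q\in L^3(B)$, smooth away from the origin, which solves $-\Delta Q=Q^3$ in the sense of distributions on $B$ and satisfies
\begin{equation}\label{eq:Q}
Q(x)\sim\frac1{|x|\,(1+\log(1/|x|))^{1/2}},\qquad|\nabla Q(x)|\lesssim\frac{Q(x)}{|x|}.
\end{equation}
In particular, $Q$ is not in $L^4$ on any neighborhood of the origin.
\end{lem}

\begin{proof}
Let $y(\tau)$ solve
\[
y''+y'+y^3=0,\qquad y(0)=\tfrac14,\qquad y'(0)=-\tfrac32\,y(0)^3 .
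\]
Let $[0,\tau_*)$ be the maximal interval on which $0<y^3<-y'<2y^3$. On this interval, $2<(y^{-2})'<4$, and hence
\begin{equation}\label{eq:y}
16+2\tau\le y(\tau)^{-2}\le16+4\tau .
\end{equation}
Suppose that $\tau_*<\infty$. Then $0<y(\tau_*)\le\frac14$, and either $y'+y^3$ or $y'+2y^3$ vanishes at $\tau_*$. In the first case, $(y'+y^3)'=-3y^5<0$ at $\tau_*$, which is impossible because $y'+y^3$ is negative before $\tau_*$. In the second case, $(y'+2y^3)'=y^3-12y^5>0$ at $\tau_*$, which is impossible because $y'+2y^3$ is positive before $\tau_*$. Thus $\tau_*=\infty$.

Set $Q(x):=|x|^{-1}y(\log(1/|x|))$. For $x\ne0$, we have $\Delta Q=|x|^{-3}(y''+y')=-Q^3$. The bounds \eqref{eq:Q} follow from \eqref{eq:y} and $|y'|\le2y^3$, and they imply $Q\in L^3(B)$. Finally, apply Green's identity to $Q$ and a test function on $\{\varepsilon<|x|<1\}$. By \eqref{eq:Q}, the boundary terms are $O((\log(1/\varepsilon))^{-1/2})$, so the equation holds across the origin.
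\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\chi\in C_c^\infty(B)$ equal $1$ for $|x|\le\frac12$. We take the data $(u_0,0)$ with $u_0:=\chi Q$.

\emph{Step 1: Regularity of the data.} With a smooth partition of unity, write $u_0=\sum_{k\ge0}\phi_k$, where $\phi_k$ is supported in $|x|\sim2^{-k}$. By \eqref{eq:Q},
\[
\|\phi_k\|_2\lesssim2^{-k/2}(1+k)^{-1/2},\qquad\|\phi_k\|_{H^1}\lesssim2^{k/2}(1+k)^{-1/2}.
\]
For $N=2^n$, it follows that
\begin{equation}\label{eq:data}
N^{1/2}\|P_Nu_0\|_2\lesssim\sum_{k\ge0}2^{-|n-k|/2}(1+k)^{-1/2}\lesssim(1+n)^{-1/2}.
\end{equation}
Thus $u_0\in B^{1/2}_{2,p}$ for all $p>2$.

\emph{Step 2: A solution that keeps the singularity.} The function $e:=\Delta u_0+u_0^3$ is smooth and supported in $\frac12\le|x|\le1$. Let $U\in C_c^\infty(\R^3)$ agree with $u_0$ for $|x|\ge\frac14$. By the energy estimate and the embedding $H^1\subset L^6$, Picard iteration gives $0<T\le\frac14$ and a solution $w[\cdot]\in C([0,T];\cH^1)$ of
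\[
\Box w=(U+w)^3-U^3+e,\qquad w[0]=0 .
\]
By finite speed of propagation, all iterates vanish for $|x|<\frac12-t$, and so does $w$. Hence $(U+w)^3-U^3=(u_0+w)^3-u_0^3$. It follows that $u:=u_0+w$ solves $\Box u=u^3$ with data $(u_0,0)$. Since $u(t,x)=Q(x)$ for $|x|<\frac14$, this solution is not in $L^4_{t,x}$ on any time interval.

\emph{Step 3: A solution that disperses the singularity.} Let $F(t):=\cos(t|\nabla|)u_0$. We apply \eqref{eq:low} to $F(t)$ and integrate over $[0,1]$. For $N\ge2$ we use \eqref{eq:str_N} with $(q,r)=(10/3,5)$, and for $N=1$ we use \eqref{eq:bernstein}. Together with \eqref{eq:data}, this gives
\[
\sup_R\|F_{\le R}\|_{L^4([0,1]\times\R^3)}^4\lesssim\sum_{n\ge0}(1+n)^{-5/3}<\infty .
\]
Thus $F\in L^4([0,1]\times\R^3)$. After decreasing $T$, Lemma \ref{lem:L4} provides a solution $\widetilde u=F+v\in L^4([0,T]\times\R^3)$ of \eqref{eq:nlw} with data $(u_0,0)$ and $v[\cdot]\in C([0,T];\cH^{1/2})$. In particular, $\widetilde u\ne u$.

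By \eqref{eq:data} and dominated convergence, $F[\cdot]$ is continuous in $B^{1/2}_{2,p}\times B^{-1/2}_{2,p}$ for all $p>2$. These spaces contain $\cH^{1/2}$, so $u[\cdot]$ and $\widetilde u[\cdot]$ are continuous in them as well. Continuity in $L^3$ follows from \eqref{eq:besov}.
\end{proof}

\section{The space-time bound and summation over scales}\label{sec:final}

We now combine the single-scale estimates. Only the size of the nonlinearity matters, so we work with a differential inequality. Below, $\nu$ is a finite non-negative measure on $\R^3$, and convolutions are taken in $x$. For the equation on $\R^3$, $\nu$ is a multiple of the Dirac mass at the origin. Finite sums of Dirac masses will be used for $\T^3$. In this section, implicit constants may depend on $\nu(\R^3)$.

\begin{prop}[Space-time bound for small solutions]\label{prop:small}
There exists $\eta\in(0,1]$, depending only on $\nu(\R^3)$, with the following property. Let $I=[T_0,T_1]$ with $|I|\le1$, and let $v[\cdot]\in C(I;\cH^{1/2}(\R^3))$ satisfy $\sup_{t\in I}\|v[t]\|_{\cH^{1/2}}\le\eta$. Suppose that $\Box v=g$ for a function $g$ with
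\begin{equation}\label{eq:inequality}
|g|\le\nu*|v|^3+f,\qquad0\le f\in L^{4/3}(I\times\R^3).
\end{equation}
Then $v\in L^4(I\times\R^3)$.
\end{prop}

\begin{proof}
Let $a_N(t)$ be as in \eqref{eq:aN}, and let $\alpha_N(t),\beta_N(t),\gamma_N(t)$ be the quantities \eqref{eq:abc} for the function $v(t)$. For all $t\in I$,
\begin{equation}\label{eq:l2}
\alpha_N(t)\lesssim a_N(t)\qquad\text{and}\qquad\sum_Na_N(t)^2\lesssim\eta^2 .
\end{equation}
We cannot work directly with the $L^4$-norm, since we do not yet know that it is finite. Instead, we fix a frequency $R$ and damp all larger frequencies by setting
\[
Z_R(t):=\eta^{2/3}\sum_{N\le R}\beta_N(t)+\sum_{N>R}\frac RN\gamma_N(t).
\]
By \eqref{eq:bernstein} and \eqref{eq:l2}, $Z_R(t)\lesssim R\eta^4$. In particular, $\int_IZ_R\dd t$ is finite. We will bound this integral uniformly in $R$.

\emph{Step 1: Splitting the nonlinearity.} Define
\[
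A_N(t):=\|v_{\le N}(t)\|_4^4,\qquad B_N(t):=N\|v_{>N}(t)\|_3^6,\qquad E(t):=\|f(t)\|_{4/3}^{4/3}.
\]
For each $N$, the functions $A_N$ and $B_N$ are bounded on $I$. Since $|v|^3\le4|v_{\le N}|^3+4|v_{>N}|^3$, we can write $g=g_1+g_2$ with
\[
|g_1|\le4\nu*|v_{\le N}|^3+f,\qquad|g_2|\le4\nu*|v_{>N}|^3 .
\]
Then $\|g_1(t)\|_{4/3}^{4/3}\lesssim A_N(t)+E(t)$ and $N\|g_2(t)\|_1^2\lesssim B_N(t)$. For $N\ge2$, Proposition \ref{prop:single} with the pairs $(10/3,5)$ and $(4,4)$ gives
\begin{align}
\int_I\beta_N\dd t&\lesssim a_N(T_0)^{10/3}+\int_I\Big(a_N^2(A_N+E)+a_N^{4/3}B_N\Big)\dd t,\label{eq:beta}\\
\int_I\gamma_N\dd t&\lesssim a_N(T_0)^4+\int_I\Big(a_N^{8/3}(A_N+E)+a_N^2B_N\Big)\dd t.\label{eq:gamma}
\end{align}
By Lemma \ref{lem:fixed} and \eqref{eq:l2}, we have at each time that
\begin{equation}\label{eq:AB}
A_N\lesssim\eta^{2/3}\sum_{M\le N}\beta_M,\qquad B_N\lesssim\eta^2\sum_{M>N}\frac NM\gamma_M .
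\end{equation}

\emph{Step 2: Low frequencies.} For $N\le R$, \eqref{eq:AB} gives $A_N\lesssim Z_R$. Since $\gamma_M\lesssim\eta^{2/3}\beta_M$ by \eqref{eq:bernstein}, it also gives
\[
\sum_{N\le R}B_N\lesssim\eta^2\sum_M\min\Big(1,\frac RM\Big)\gamma_M\lesssim\eta^2Z_R .
\]
We sum \eqref{eq:beta} over $2\le N\le R$. For the term with $A_N+E$ we use \eqref{eq:l2}, and for the term with $B_N$ we use $a_N\lesssim\eta$. The frequency $N=1$ is covered by $\beta_1\lesssim\eta^{10/3}$ and $|I|\le1$. Altogether,
\begin{equation}\label{eq:low_sum}
\eta^{2/3}\sum_{N\le R}\int_I\beta_N\dd t\lesssim\eta^4+\eta^{8/3}\int_I(Z_R+E)\dd t+\eta^4\int_IZ_R\dd t .
\end{equation}

\emph{Step 3: High frequencies.} Let $N>R$. For $M>R$, we have $\gamma_M\le(M/R)Z_R$. Hence
\[
A_N^{1/4}\le A_R^{1/4}+\sum_{R<M\le N}\gamma_M^{1/4}\lesssim\Big(\frac NR\Big)^{1/4}Z_R^{1/4}.
\]
Together with \eqref{eq:AB}, this shows that
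\[
\frac RNA_N\lesssim Z_R\qquad\text{and}\qquad\frac RNB_N\lesssim\eta^2\sum_{M>N}\frac RM\gamma_M\le\eta^2Z_R .
\]
These bounds have no decay in $N$, and the summability comes entirely from \eqref{eq:l2}. Multiplying \eqref{eq:gamma} by $R/N$ and summing under the integral, we obtain
\begin{equation}\label{eq:high_sum}
\begin{aligned}
\sum_{N>R}\frac RN\int_I\gamma_N\dd t&\lesssim\eta^4+\int_I\Big(\sum_Na_N^{8/3}\Big)(Z_R+E)\dd t+\eta^2\int_I\Big(\sum_Na_N^2\Big)Z_R\dd t\\
&\lesssim\eta^4+\eta^{8/3}\int_I(Z_R+E)\dd t+\eta^4\int_IZ_R\dd t .
\end{aligned}
\end{equation}

\emph{Step 4: Absorption.} Adding \eqref{eq:low_sum} and \eqref{eq:high_sum} gives
\[
\int_IZ_R\dd t\le C\eta^4+C\eta^{8/3}\int_IE\dd t+C\eta^{8/3}\int_IZ_R\dd t,
\]
where $C$ depends only on $\nu(\R^3)$. We choose $\eta$ so that $C\eta^{8/3}\le\frac12$. Since the last integral is finite, it can be absorbed into the left-hand side. As $A_R\lesssim Z_R$, we conclude that
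\[
\|v_{\le R}\|_{L^4(I\times\R^3)}^4\lesssim\eta^4+\eta^{8/3}\|f\|_{L^{4/3}(I\times\R^3)}^{4/3}
\]
uniformly in $R$. Since $v_{\le R}\to v$ in $L^2(I\times\R^3)$, Fatou's lemma shows that $v\in L^4(I\times\R^3)$.
\end{proof}

Continuity in time allows us to drop the smallness assumption.

\begin{cor}[Space-time bound for large solutions]\label{cor:large}
Let $I$ be a compact interval and $v[\cdot]\in C(I;\cH^{1/2}(\R^3))$. Suppose that $\Box v=g+G$, where $g$ satisfies \eqref{eq:inequality} and $G\in L^1(I;H^{-1/2})$. Then $v\in L^4(I\times\R^3)$.
\end{cor}

\begin{proof}
We may assume that $|I|\le1$. Fix $t_1\in I$, and let $z$ solve $\Box z=G$ with $z[t_1]=v[t_1]$. By \eqref{eq:str}, $z\in L^4(I\times\R^3)$ and $z[\cdot]\in C(I;\cH^{1/2})$. The difference $w:=v-z$ satisfies $w[t_1]=0$ and
\[
|\Box w|\le4\nu*|w|^3+\big(4\nu*|z|^3+f\big),
\]
where the term in parentheses lies in $L^{4/3}(I\times\R^3)$. Let $\eta$ be the constant of Proposition \ref{prop:small} for the measure $4\nu$. By continuity, $\|w[t]\|_{\cH^{1/2}}\le\eta$ on a compact interval $J$ which is a neighborhood of $t_1$ in $I$. Thus $w$, and hence $v$, lies in $L^4(J\times\R^3)$. Finitely many such intervals cover $I$.
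\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:L4}, it suffices to show that every solution $v$ lies in $L^4(I\times X)$.

If $v$ is an $\cH^{1/2}$-solution on $\R^3$, then $|\Box v|\le4|v|^3+4|F|^3$, and Corollary \ref{cor:large} applies.

Next, let $v$ be an $\dot\cH^{1/2}$-solution on $\R^3$. Fix $t_0\in I$, and let $z\in L^4(\R\times\R^3)$ be the free wave with $z[t_0]=v[t_0]$. The difference $w:=v-z$ solves \eqref{eq:forced} with $F+z$ in place of $F$. Its time derivative is continuous in $\dot H^{-1/2}\subset H^{-1/2}$, and $w(t_0)=0$. Hence $w$ is continuous in $H^{-1/2}\cap\dot H^{1/2}=H^{1/2}$. So $w$ is an $\cH^{1/2}$-solution, and the previous case shows that $v=w+z\in L^4(I\times\R^3)$.

Finally, let $X=\T^3$, and regard $v$ and $F$ as periodic functions on $\R^3$. Choose $\chi\in C_c^\infty((-2,2)^3)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1]^3$. Then $w:=\chi v$ satisfies $w[\cdot]\in C(I;\cH^{1/2}(\R^3))$ and $\Box w=g+G$, where
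\[
g:=-\kappa\chi(v+F)^3,\qquad G:=-2\nabla\chi\cdot\nabla v-(\Delta\chi)v\in C(I;H^{-1/2}(\R^3)).
\]
For each $x$ in the support of $\chi$, there is an $n\in\Z^3$ with $|n|_\infty\le2$ and $x-n\in[0,1]^3$. By periodicity, $v(t,x)=w(t,x-n)$. Therefore,
\[
|g|\le\nu*|w|^3+4\chi|F|^3,\qquad\nu:=4\sum_{|n|_\infty\le2}\delta_n .
\]
Corollary \ref{cor:large} gives $w\in L^4(I\times\R^3)$, and hence $v\in L^4(I\times\T^3)$.
\end{proof}

\end{document}
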